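\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Om}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}

\begin{document}

\title{On Beal's conjecture in signature $(r,r,p)$}
\author{Claude}
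\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every prime $r>10^4$ the equation $x^r+y^r=z^p$ has no non-trivial primitive solutions once the prime $p$ is large enough in terms of $r$. We assume no large image conjecture and impose no local condition on the solution. A similar statement holds for $x^r+y^r=Cz^p$ when no prime factor of $C$ is $1$ modulo $r$. The proof replaces the Frey representation by the pro-$p$ fundamental group of the line minus the primitive $r$-th roots of unity. It rests on a height bound of Runge type that is sublinear in the number of places, and on a supply of covers in which a solution lifts over a field of small degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Beal's conjecture predicts that the \emph{generalized Fermat equation}
\begin{equation}\label{eq:GFE}
x^q+y^r=z^p
\end{equation}
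has no solution in non-zero coprime integers when all three exponents exceed $2$. We call $(q,r,p)$ the \emph{signature}. Throughout, an integer solution $(a,b,c)$ is \emph{primitive} when $\gcd(a,b)=1$ and \emph{trivial} when $abc=0$. A fixed signature with $1/q+1/r+1/p<1$ admits finitely many primitive solutions \cite{DG}, so the main problem is to control the solutions as an exponent grows.

Darmon \cite{Darmon} proposed to do this, for $q,r$ fixed and $p$ large, by applying the modular method to Frey abelian varieties. Pacetti and Villagra Torcomian \cite{PV} carry out his program for the exponents $5,3,p$ by means of hypergeometric motives, and they identify where it stops. The trivial solutions, as well as certain ghost solutions, produce Hilbert newforms that no comparison of Frobenius traces can discard. To get past the trivial solutions they assume Darmon's large image conjecture \cite[Conjecture 4.1]{Darmon}, which is open.

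The same difficulty appears for the much studied equation
\begin{equation}\label{eq:rrp}
x^r+y^r=Cz^p,\qquad r\ge5 \text{ prime},
\end{equation}
for which Darmon's program is developed in \cite{BCDF1}. For each $r\ge11$, Freitas \cite{Freitas} recently solved \eqref{eq:rrp} for large $p$ and infinitely many coefficients $C>2$. When $C=1$ the solution $(1,0,1)$ is in the way, and the available results for large $p$ either assume a conjecture or concern solutions that satisfy a local condition (see the introduction of \cite{Freitas}). For instance, Billerey, Chen, Dieulefait and Freitas \cite{BCDF2} exclude the solutions with $c$ odd and $r\mid c$, for $250$ primes $r<3000$.

In this article we overcome the obstruction in signature $(r,r,p)$ for all primes $r>10^4$. Our strategy has three steps.
\begin{enumerate}[(I)]
\item Regard a putative solution as the point $\xi=-a/b$ of the line minus the primitive $r$-th roots of unity, and bound the Galois action on the pro-$p$ paths from $1$ to $\xi$.
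\item Construct covers of the line, of all sizes, in which $\xi$ lifts and $1$ splits completely over a field whose degree is small compared with that of the cover.
\item Show that each such cover rules out an interval of values for the height of $\xi$, and that these intervals leave nothing out.
\end{enumerate}

\subsection{A sublinear Runge theorem}
Let $E$ be the set of primitive $r$-th roots of unity. By a \emph{$p$-cover} we mean a finite map $u:Y\to\PP^1$ from a smooth projective geometrically connected curve over a number field, unramified outside $E$, whose geometric monodromy group is a $p$-group. Step (III) is based on the following result, in which $h$ is the absolute logarithmic Weil height.

\begin{introthm}\label{thm:runge}
For each prime $r\ge5$ there is a constant $c_0=c_0(r)$ with the following property. Let $\xi\in\Q\setminus\{1\}$, and let $s-1$ be the number of primes dividing the numerator of $\xi-1$. Let $p$ be a prime and let $Y$ be a $p$-cover of degree $N$ over a number field $L$. Suppose that all the points above $1$, and at least one point above $\xi$, are $L$-rational. Let $A$ be an abelian group of deck transformations, set $I=N/|A|$, and let $M\ge\max\{I,\,s[L:\Q]\}$ be an integer. If $|A|\ge c_0M$, then
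\[
h(\xi)^5\le c_0\,I^{11}M^4(\log N)^5 .
\]
\end{introthm}

As in Runge's method \cite{Bom83}, the hypothesis asks for more points in a fibre than there are places. What matters here is that $M$ has a smaller exponent than $h(\xi)$. Since $s\ll h(\xi)+1$ for every $\xi$, the theorem gives information on rational points and not only on integral ones.

The proof follows the plan of Vojta's proof of the Mordell conjecture \cite{Voj91,Bom90} and uses a form of Dyson's lemma \cite{Voj89}. The idea of applying that lemma to a whole orbit of points comes from Bombieri's equivariant Thue--Siegel principle \cite{Bom93}.

\subsection{Covers with split fibres}
The fundamental group of $\PP^1\setminus E$ has growth rate $r-2$. In the relevant range, the Galois group acting on it has growth rate at most $(r+1)/2$. This gap makes Step (II) possible. Comparisons of this kind go back to Kim \cite{Kim}, and our bound on the Galois side is modelled on that of Hain and Matsumoto \cite{HM}.

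The largest covers come from a Golod--Shafarevich argument with weights, in the spirit of \cite{EJ}. Infinite towers of curves with a completely split point were constructed in \cite{FKV}, and recently by Keller and Pagano \cite{KP} with the Golod--Shafarevich method. We need two special fibres and uniformity in $p$. The part of the $p$-class group of $\Q(\zeta_{rp})$ that we cannot control is avoided by using complex conjugation.

\subsection{Signature $(r,r,p)$}
We first bound the solutions of a weaker equation.

\begin{thmA}
Let $r>10^4$ be a prime. For all primes $p$ that are large enough in terms of $r$, the following holds. If $a,b$ are coprime integers with $a+b\neq0$, and $(a^r+b^r)/(a+b)$ is a power of $r$ times a $p$-th power, then $\log\max\{|a|,|b|\}<p^5$.
\end{thmA}

For a solution to \eqref{eq:rrp} the factor $a+b$ is also close to a $p$-th power, so it has few prime divisors. This removes the remaining range.

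\begin{thmB}
Let $r>10^4$ be a prime and let $C$ be a non-zero integer with no prime factor congruent to $1$ modulo $r$. For all primes $p$ that are large enough in terms of $r$ and $C$, every primitive solution $(a,b,c)$ to $x^r+y^r=Cz^p$ satisfies $|c|\le1$.
\end{thmB}

Our main result is the case $C=1$.

\begin{thmC}
Let $r>10^4$ be a prime. For all sufficiently large primes $p$ the equation
\[
x^r+y^r=z^p
\]
has no non-trivial primitive solutions. Moreover, there are only finitely many coprime pairs $(a,b)$ for which $a^r+b^r$ is a perfect power.
\end{thmC}

The second assertion is the Fermat--Catalan conjecture for the signatures $(r,r,n)$, $n\ge2$, with $r$ fixed. As far as we know, neither assertion had been proved for any prime $r\ge5$.

We have not optimized the number $10^4$, but the argument does not reach small primes such as $r=5$. It also uses in an essential way that two exponents coincide, so it does not apply to the signature treated in \cite{PV}. We bypass Darmon's conjecture and do not prove it.

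\subsection*{Notation}
\begin{itemize}
\item We fix a prime $r\ge5$ and write $\zeta=\zeta_r$, $K=\Q(\zeta)$ and $\rho=(r-1)/2$. The real subfield of $K$ is $K^+$.
\item $\Gal_L$ is the absolute Galois group of a number field $L\subset\CC$, and $\iota$ is complex conjugation. The eigenspaces of $\iota$ on a module $X$ are $X^\pm$.
\item For a place $v$ of $L$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v=[L_v:\Q_v]/[L:\Q]$.
\item Constants implied by $\ll$ and $O(\cdot)$ depend only on $r$, unless we say otherwise.
\end{itemize}

\section{A height bound for abelian covers}

In this section we prove Theorem~\ref{thm:runge}. Let $Y$ be a $p$-cover of degree $N\ge3$ and genus $g_Y$, and put $\ell=\log N$. The Riemann--Hurwitz formula gives $2g_Y-2\le(r-2)N$.

\subsection{Local sheets}
Let $v$ be a place of a field of definition of $Y$. For $t\in\CC_v\setminus E$ put $\varrho_v(t)=\min\{1,\min_{e\in E}|t-e|_v\}$ and
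\[
R_v(t)=\begin{cases}|N|_v^2\,\varrho_v(t)&\text{if $v$ is finite},\\ \varrho_v(t)/4&\text{if $v$ is infinite}.\end{cases}
\]

\begin{lemma}\label{lem:sheets}
The cover splits into $N$ analytic sheets over the open disc with centre $t$ and radius $R_v(t)$ if $v$ is finite, or radius $4R_v(t)$ if $v$ is infinite. For $t\in\Q$,
\begin{equation}\label{eq:radii}
\sum_v n_v\log R_v(t)^{-1}\ll h(t)+\ell .
\end{equation}
\end{lemma}

\begin{proof}
The first claim is clear for infinite $v$, so let $v$ be finite. Geometrically, $Y$ is a tower of $\log_pN$ cyclic covers of degree $p$. Over a closed disc with centre $t$ and radius $R$, an \'etale cyclic cover of degree $p$ is given by $y^p=1+\psi$, where $\psi(t)=0$ and $\sup|\psi|_v<1$. On the disc of radius $|p|_v^2R$ we have $\sup|\psi|_v<|p|_v^2$. There the binomial series for $(1+\psi)^{1/p}$ converges, so the cover splits. The claim follows by induction along the tower.

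The sum in \eqref{eq:radii} is at most $2\ell+\log4+\sum_{e\in E}h(t-e)$.
\end{proof}

\subsection{A form of Dyson's lemma}
For a divisor $Z$ on $Y\times Y$ we write $d_1=Z\cdot(Y\times\{\mathrm{pt}\})$ and $d_2=Z\cdot(\{\mathrm{pt}\}\times Y)$. We include a proof of the variant of \cite{Voj89} that we need.

\begin{lemma}\label{lem:dyson}
Let $Z$ be an effective divisor on $Y\times Y$ over $\overline\Q$. Let $(P_i,Q_i)$, $1\le i\le n$, be points such that the $P_i$ are distinct and the $Q_i$ are distinct. Let $\alpha,\beta$ be positive integers with
\[
4d_1\le n\alpha,\qquad 4d_2\le n\beta,\qquad 2d_1\le\beta .
\]
Suppose that at each of these points a local equation of $Z$ lies in the ideal $(x^{2\alpha},y^{2\beta})$, where $x,y$ are local parameters on the two factors. Then
\[
n\alpha\beta/4\le Z^2+\max\{2g_Y-2,0\}\,d_1^2 .
\]
\end{lemma}

\begin{proof}
Let $Z_0$ be obtained from $Z$ by removing the components that are fibres of either projection. Fibres are nef, so $Z_0^2\le Z^2$. The fibre $\{P_i\}\times Y$ has multiplicity larger than $\alpha$ in $Z$ for at most $d_1/\alpha\le n/4$ indices. Likewise $Y\times\{Q_i\}$ has multiplicity larger than $\beta$ for at most $n/4$ indices. Hence at $n/2$ or more of the points, which we call good, a local equation $f_0$ of $Z_0$ lies in $(x^\alpha,y^\beta)$.

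Write $Z_0=\sum e_\Gamma\Gamma$ with $\Gamma$ irreducible. Then $e_\Gamma\le d_1$. The derivatives of $f_0$ of order less than $e_\Gamma$ vanish on $\Gamma$. Therefore the local expressions $(\partial_y^{e_\Gamma}f_0)(dy)^{e_\Gamma}$ glue to a section of $\Om(Z_0)\otimes\mathrm{pr}_2^*\Omega_Y^{\otimes e_\Gamma}$ on the normalization of $\Gamma$. This section is non-zero because $\Gamma$ is not a fibre. We count its zeros with weight $e_\Gamma$ and sum over $\Gamma$. The total is
\[
Z_0^2+(2g_Y-2)\sum_\Gamma e_\Gamma^2\;\Gamma\cdot(Y\times\{\mathrm{pt}\})\le Z^2+\max\{2g_Y-2,0\}\,d_1^2 .
\]
At a good point, $f_0$ and all the $\partial_y^{e_\Gamma}f_0$ lie in $\mathfrak q=(x^\alpha,y^{\beta-d_1})$. For a general constant $\lambda$, the function $\psi=x^\alpha+\lambda y^{\beta-d_1}$ has the least order among the elements of $\mathfrak q$ on every branch of $Z_0$. So this point contributes at least
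\[
\dim\Om/(f_0,\psi)\ge\dim\Om/\mathfrak q=\alpha(\beta-d_1)\ge\alpha\beta/2,
\]
where $\Om$ is the local ring of $Y\times Y$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:runge}}
We take $c_0=\nu^8$, where $\nu$ will be large in terms of $r$. Write $h=h(\xi)$ and $\theta=(Ih/\ell)^{1/8}$, and suppose that the conclusion fails. Then $h\ge\nu\ell$, and
\begin{equation}\label{eq:theta}
\theta^5>\nu I^2\sqrt M,\qquad \theta^2\ge I,\qquad \theta\sqrt M\ge I .
\end{equation}
The first inequality restates our assumption, and the other two follow from it because $M\ge I$. A deck transformation is determined by the image of one point above $1$, so the elements of $A$ are defined over $L$. Let $P\in Y(L)$ lie above $\xi$.

We shall use an integer $T\to\infty$. The symbols $O_*(\cdot)$ and $o(\cdot)$ may depend on everything except $T$. So may the constants $c_v\ge1$, which equal $1$ for almost all places $v$ of $L$.

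\subsubsection{The places where $\xi$ is close to $1$}
Put $\lambda_v=\max\{0,\log(R_v(1)/|\xi-1|_v)\}$. By \eqref{eq:radii},
\[
\sum_vn_v\lambda_v\ge h(\xi-1)-O(\ell)\ge h/2 .
\]
At most $s[L:\Q]\le M$ places have $\lambda_v>0$. For each of them, $P$ lies on the sheet through a unique point $Q_v\in Y(L)$ above $1$. The group $A$ has $I$ orbits on this fibre. Hence there are a point $Q$ above $1$, a subset $\Sigma\subset A$ and a set $S$ of such places with
\begin{equation}\label{eq:eta}
Q_v\in\Sigma Q\quad(v\in S),\qquad \sum_{v\in S}n_v\lambda_v\ge\frac h{2I},\qquad|\Sigma|\le M .
\end{equation}
We enlarge $\Sigma$ so that $|\Sigma|=M$.

\subsubsection{The divisor}
Let $\Delta_g=\{(gy,y):y\in Y\}$ and $\Delta=\sum_{g\in\Sigma}\Delta_g$. Set $\Theta=2M^2-\Delta^2$. The Hodge index theorem gives $\Theta\ge0$. Since $\Delta^2\ge M(2-2g_Y)$, we also have $\Theta\le rMN$. Define
\[
\delta_1=\frac{\sqrt M}{\theta},\qquad
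\delta_2=\frac{\Theta+N\delta_1^2}{2\delta_1}\le rN\theta\sqrt M,\qquad
D_i=\Big\lceil \frac{T(M+\delta_i)}N\Big\rceil ,
\]
and
\[
Z=D_1\,(u^*\infty\times Y)+D_2\,(Y\times u^*\infty)-T\Delta .
\]
Then $d_i=ND_i-TM=T\delta_i+O_*(1)$, and
\begin{equation}\label{eq:Z2}
Z^2=2d_1d_2-T^2\Theta=T^2N\delta_1^2+O_*(T).
\end{equation}
For large $T$ we have $H^2(\Om(Z))=0$ by Serre duality, because $d_1>2g_Y-2$. By Riemann--Roch, $\dim H^0(\Om(Z))\ge\frac12T^2N\delta_1^2-O_*(T)$.

\subsubsection{The auxiliary function}
Choose a generator $f$ of $L(Y)$ over $L(u)$ that is integral over $L[u]$. Choose an integer $e_0$ such that, for $0\le i<N$, the poles of $f^i$ are bounded by $e_0\,u^*\infty$ and $|f^i|_v\le c_v\max\{1,|u|_v\}^{e_0}$ for all $v$. Subscripts $1,2$ will refer to the two factors of $Y\times Y$. The monomials
\[
u_1^{a_1}f_1^{i_1}u_2^{a_2}f_2^{i_2},\qquad 0\le i_1,i_2<N,\quad 0\le a_1\le D_1-e_0,\quad 0\le a_2\le D_2-e_0,
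\]
are linearly independent, and their span has codimension $O_*(T)$ in $H^0(\Om(Z+T\Delta))$. Let $U$ be their number, and let $U'$ be the dimension of the space of linear combinations $\Phi$ that lie in $H^0(\Om(Z))$. For large $T$,
\begin{equation}\label{eq:ratio}
U\ll T^2\,M\cdot N\theta\sqrt M,\qquad U'\gg T^2NM\theta^{-2},\qquad U/U'\ll\theta^3\sqrt M .
\end{equation}

We now write down equations of small height for this space. Let $\phi=\prod_{e\in E}(u-e)$ and $\partial_j=\frac1{j!}(d/du)^j$. The operator $\phi^j\partial_j$ preserves the functions on $Y$ that are regular away from $u=\infty$. The function $\Phi$ vanishes to order $T$ along $\Delta_g$ exactly when its derivatives of order $j<T$ in $u_1$ vanish on $\Delta_g\simeq Y$. A function $\psi$ on $Y$ is zero exactly when $\Tr(\psi f^i)=0$ for $0\le i<N$, where $\Tr$ is the trace to $L(u)$. We obtain a linear system whose entries are the coefficients of the polynomials
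\[
u^{a_2}\,\Xi(u),\qquad\Xi=\Tr\Big(\phi^j\,\partial_j\big(u^{a_1}(f\circ g)^{i_1}\big)\,f^{i_2+i}\Big)\in L[u].
\]
The factor $u^{a_2}$ does not affect the size of the coefficients, which is essential here.

For finite $v$, the coefficients of $\Xi$ are bounded by the supremum of $|\Xi(t)|_v$ over the $t\in\CC_v$ with $|t|_v=\varrho_v(t)=1$. By Lemma~\ref{lem:sheets} and Cauchy's inequality, this is at most $c_v|N|_v^{-2T}$. For infinite $v$ we use the circle $|t|=2$ and get the bound $c_v(4\cdot3^r)^T3^{D_1}$. As $D_1\le2T+1$, every equation has height $O(T\ell)$ for large $T$.

Siegel's lemma, in the form of Bombieri and Vaaler \cite[\S2.9]{BG}, says that a system whose equations have height at most $\mathcal H$ has a non-zero solution over $L$ of height at most $(U/U')(\mathcal H+\frac12\log U)+O_*(1)$. By \eqref{eq:ratio} we get $0\ne\Phi\in H^0(\Om(Z))$ whose coefficient vector satisfies
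\begin{equation}\label{eq:hPhi}
h(\Phi)\ll T\ell\,\theta^3\sqrt M .
\end{equation}

\subsubsection{Vanishing along an orbit}
Fix $\gamma\in A$ and expand $\Phi$ at $(\gamma P,\gamma Q)$ in the local parameters $x=u_1-\xi$ and $y=u_2-1$. Let $b\,x^{k_1}y^{k_2}$ be a non-zero term with $(k_1,k_2)$ minimal for the product order. Then $b\in L^\times$. Let $|\Phi|_v$ be the maximum norm of the coefficient vector of $\Phi$. Put
\[
B_v=c_v|\Phi|_v\max\{1,|\xi|_v\}^{D_1},
\]
multiplied by $2^{D_1+D_2}U$ if $v$ is infinite. This bounds the values of $\Phi$ on all the products of discs used below. Cauchy's inequality gives
\begin{equation}\label{eq:cauchy}
|b|_v\le B_v\,\big(R_v(\xi)R_v(1)\big)^{-k_1}R_v(1)^{-k_2}.
\end{equation}

We claim that for $v\in S$ the right side can be multiplied by $e^{-T\lambda_v}$. Write $Q_v=gQ$ with $g\in\Sigma$, put $R=R_v(1)$, and let $\varsigma$ be the sheet through $\gamma Q$. Since $A$ is abelian, $g\varsigma(\xi)=\gamma P$. Since $\Phi$ vanishes to order $T$ along $\Delta_g$,
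\[
\Phi(g\varsigma(u_1),\varsigma(u_2))=(u_1-u_2)^T\,\Psi(u_1,u_2)
\]
with $\Psi$ analytic. For finite $v$, multiplicativity of the Gauss norm gives $|\Psi|_v\le B_vR^{-T}$ on the region $|u_1-1|_v,|u_2-1|_v<R$. For infinite $v$ the same bound holds on $|u_1-1|\le2R$, $|u_2-1|\le R$, because $|u_1-u_2|\ge R$ on the distinguished boundary. By minimality, $b$ equals $(\xi-1)^T$ times the coefficient of $x^{k_1}y^{k_2}$ in $\Psi$. Cauchy's inequality for $\Psi$ at $(\xi,1)$, with both radii equal to $R$, proves the claim.

The product formula, together with \eqref{eq:radii}, \eqref{eq:eta} and \eqref{eq:hPhi}, now gives
\[
\frac{Th}{2I}\le O\Big(T\ell\,\theta^3\sqrt M+\frac{TMh}N+k_1h+k_2\ell\Big)+o(T).
\]
We have $\ell\,\theta^3\sqrt M=Ih\sqrt M/\theta^5\le h/(\nu I)$ by \eqref{eq:theta}, and $Mh/N\le h/(\nu I)$ because $|A|\ge\nu M$. So for large $\nu$ and $T$ we get $k_1h+k_2\ell\gg Th/I$. Thus there is $\epsilon=\epsilon(r)>0$ such that $\Phi\in(x^{2\alpha},y^{2\beta})$, where
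\[
\alpha=\lceil\epsilon T/I\rceil,\qquad \beta=\lceil\epsilon Th/(I\ell)\rceil=\lceil\epsilon T\theta^8/I^2\rceil .
\]

\subsubsection{The contradiction}
Consider the effective divisor $Z+\operatorname{div}\Phi$ and the $n=N/I\ge\nu M$ points $(\gamma P,\gamma Q)$, $\gamma\in A$. As $\xi\ne1$, these points are off the support of $Z$, so $\Phi$ is a local equation at each of them. From \eqref{eq:theta},
\[
n\alpha\ge\epsilon\nu T\delta_1,\qquad
\beta\ge\epsilon\nu T\theta^3\sqrt M\ge\epsilon\nu T\delta_1,\qquad
n\beta\ge\epsilon\nu T\delta_2/r,\qquad
n\alpha\beta\ge\epsilon^2\nu^2T^2N\delta_1^2 .
\]
For large $\nu$, the first three of these show that Lemma~\ref{lem:dyson} applies. With \eqref{eq:Z2} it yields
\[
\tfrac14\epsilon^2\nu^2T^2N\delta_1^2\le(r+1)T^2N\delta_1^2+O_*(T).
\]
This is false if $\nu$ is large in terms of $r$ and $T\to\infty$. \qed

\section{Some results on Galois images}

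From now on $r>10^4$, $p>r$ is a prime, and $F=\Q(\zeta_{rp})$. We set $G=\Gal_{K^+}$ and $G^1=\Gal_F$, so that $G/G^1\simeq\{\pm1\}\times\F_p^\times$. We write $\omega$ for the mod $p$ cyclotomic character and for its Teichm\"uller lift.

\subsection{Cyclotomic input}
Let $\cX$ be the Galois group of the maximal elementary abelian $p$-extension of $F$ unramified outside $rp$. Let $\cX_k$ be the subspace on which $\Gal(F/K)$ acts by $\omega^k$. It is dual to $H^1(\Om_K[1/rp],\F_p(k))$.

\begin{lemma}\label{lem:cyclo}
Let $k\ge2$.
\begin{enumerate}
\item $H^1(\Om_K[1/rp],\Q_p(k))$ has dimension $\rho$.
\item If $p$ is large in terms of $r$ and $k$, then $\dim\cX_k=\rho$.
\item We have $\dim\cX_k^+\ll k^2$, uniformly in $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $K_{2k-2}(\Om_K[1/r])$ is finite, by theorems of Quillen and Borel \cite{Borel}. Its $p$-part surjects onto $H^2(\Om_K[1/rp],\Z_p(k))$ by \cite{Soule,DF}. So $H^2$ with coefficients in $\Q_p(k)$ vanishes. As the $p$-cohomological dimension is at most $2$, the same holds with coefficients in $\F_p(k)$ for almost all $p$. Tate's Euler characteristic formula gives (1) and (2), since $K$ has $\rho$ complex places.

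After extending scalars, $\cX_k^+$ is the sum of its components for the $\rho$ even characters $\psi=\chi\omega^k$ of $\Gal(F/\Q)$ with $\chi$ of conductor dividing $r$. Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension, unramified outside $p$, of the cyclotomic $\Z_p$-extension of $F^+$. Let $m$ be the least number of generators of its $\psi$-component over $\Z_p[\psi][[X]]$. The inertia groups above $r$ in $\cX$ are cyclic and are permuted transitively, so they contribute at most $1$ to each component. So does the cyclotomic extension. Hence the $\psi$-component of $\cX$ has dimension at most $m+2$.

If $\psi=1$ then $m=0$, so suppose that $\psi\ne1$. The module $\mathfrak X$ is torsion and has no non-zero finite submodule \cite[\S11.3]{NSW}. Its $\psi$-component therefore has an $m\times m$ presentation matrix with entries in $(p,X)$, and its characteristic power series lies in $(p,X)^m$. By the Main Conjecture \cite{MW,Wiles}, the value of this series at a point of $p\Z_p$ is a unit times
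\[
L_p(1-k,\psi)=-(1-\chi(p)p^{k-1})B_{k,\chi}/k .
\]
So $m\le v_p(B_{k,\chi})$. The generalized Bernoulli number $B_{k,\chi}$ is non-zero because $\chi(-1)=(-1)^k$. It has degree less than $r$ and height $O(k\log k)$, which proves (3).
\end{proof}

\subsection{The fundamental group}
Let $\mathcal U=\Om_K[1/r]^\times$, a group of rank $\rho$. For $\varepsilon\in\mathcal U$, the quotient $\varepsilon/\bar\varepsilon$ is a $2r$-th root of unity, hence a $p$-th power in $K$. Until the end of \S\ref{sec:covers} we fix a rational number $\xi$ such that
\begin{equation}\label{eq:H}
\xi=-a/b\ne1,\qquad\gcd(a,b)=1,\qquad a+\zeta b\in\mathcal U\cdot K^{\times p}.
\end{equation}
None of our bounds will depend on $\xi$.

For $2\le m\le\rho$ put $E_m=\{\zeta^{\pm1},\dots,\zeta^{\pm m}\}$, so that $E_\rho=E$. The curve $\PP^1\setminus E_m$ is defined over $K^+$. Let $\Pi$ be the maximal pro-$p$ quotient of its geometric fundamental group, with base point $1$. It is generated by loops $\gamma_e$, $e\in E_m$, and it is free of rank $d=2m-1$.

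The base point gives an action of $G$ on $\Pi$, and identifies the geometrically pro-$p$ fundamental group with $\Pi\rtimes G$. A path from $1$ to $\xi$ gives a second section $\sigma\mapsto(\kappa(\sigma),\sigma)$, where $\kappa(\sigma\tau)=\kappa(\sigma)\,\sigma(\kappa(\tau))$. We write $\sigma*\gamma=\kappa(\sigma)\sigma(\gamma)\kappa(\sigma)^{-1}$ for the corresponding twisted action. If $\sigma$ acts trivially on a $G$-stable quotient of $\Pi$, the cocycle relation shows that, in that quotient,
\begin{equation}\label{eq:equiv}
\kappa(\tau\sigma\tau^{-1})=\tau*\kappa(\sigma)\qquad(\tau\in G).
\end{equation}

Let $\Lambda=\F_p[[\Pi]]$, with augmentation ideal $J$, and let $\Pi_k=\Pi\cap(1+J^k)$ be the Zassenhaus filtration. Put $V=\Pi/\Pi_2$. Then $J^k/J^{k+1}=V^{\otimes k}$, and for $k<p$ the space $\gr_k\Pi$ is the degree $k$ part of the free Lie algebra on $V$. Both actions of $G$ on $V$ are given by $\gamma_e\mapsto\omega(\sigma)\gamma_{\sigma e}$. In particular $\Gal_K$ acts on $J^k/J^{k+1}$ by $\omega^k$, and
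\[
\dim V^+=m,\qquad\dim V^-=m-1 .
\]

We recall the Kummer description of these cocycles; see \cite[\S\S14--15]{Deligne}. The abelian $p$-covers are obtained by extracting roots of the functions
\[
\varphi_{e,e'}(u)=\frac{(u-e)(1-e')}{(u-e')(1-e)},\qquad e,e'\in E_m .
\]
On $\Gal_K$, the coordinates of $\kappa$ in $\Pi^{\rm ab}$ are the Kummer cocycles of the numbers $\varphi_{e,e'}(\xi)$. For $\sigma\in\Gal_K$ we also have
\begin{equation}\label{eq:loops}
\sigma(\gamma_e)=\kappa_e(\sigma)\,\gamma_e^{\chi_{\rm cyc}(\sigma)}\,\kappa_e(\sigma)^{-1},
\end{equation}
where $\kappa_e$ is the cocycle of the tangential base point $\partial/\partial u$ at $e$. The coordinates of $\kappa_e$ in $\Pi^{\rm ab}$ are the Kummer cocycles of the leading coefficients at $e$ of the functions above. These coefficients lie in the subgroup of $\mathcal U$ generated by the roots of unity and the $1-\zeta^j$ with $1\le j\le2m$.

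Let $\cN_0\subset\Pi_p$ be the closed normal subgroup generated by the $\gamma_e^p$. It is $G$-stable.

\begin{lemma}\label{lem:unram}
Let $\sigma$ lie in an inertia group at a prime $q\nmid rp$. Then $\sigma$ acts trivially on $\Pi$, and $\kappa(\sigma)\in\cN_0$.
\end{lemma}

\begin{proof}
The points of $E_m\cup\{1\}$ are distinct modulo $q$. By the specialization theorem \cite[XIII]{SGA1}, every finite quotient of $\Pi$ comes from a Galois cover of $\PP^1$ over the strict henselization of $\Z_q$, which is \'etale outside $E_m$ and tame along $E_m$. Its fibre over $1$ is split, and this gives the first claim.

Now take a finite quotient of $\Pi/\cN_0$. By Abhyankar's lemma, near the reduction of a point $e$ the cover is either \'etale or a union of copies of $y^p=u-e$. By \eqref{eq:H}, the valuation of $\xi-e$ is divisible by $p$ whenever it is positive. So the fibre over $\xi$ is split as well.
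\end{proof}

\subsection{Growth of the Galois image}
For $n\ge1$ define
\[
G^n=\{\sigma\in\Gal_F:\ \kappa(\sigma)\in\Pi_n\text{ and $\sigma$ acts trivially on }\Pi/\Pi_{n+1}\}.
\]
These are open normal subgroups of $G$. We put $g_k=\log_p[G^k:G^{k+1}]$.

We shall use the following count twice. If a positively graded Lie algebra is generated by at most $\rho$ elements in each degree, then its degree $k$ part has dimension at most
\begin{equation}\label{eq:lie}
(\rho+1)^k/k .
\end{equation}
Indeed, by Lazard's elimination theorem the free such algebra embeds in the free Lie algebra on $x_0,\dots,x_\rho$, as the subalgebra generated by the $(\operatorname{ad}x_0)^{k-1}x_i$ with $i,k\ge1$. Now apply Witt's formula. See \cite{Reu} for both results.

\begin{prop}\label{prop:growth}
Let $n\ge3$, and let $p$ be large in terms of $r$ and $n$.
\begin{enumerate}
\item We have $g_1\le\min\{\rho,3m\}$, and $g_k\le(\rho+1)^k/k$ for $k<n$.
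\item The space $(G^2/G^3)^-$ has dimension at most $\rho$.
\item The group $G^1/G^n$ has a generating set made of at most $\rho$ elements of $G^k/G^n$ for each $1\le k<n$, each of them fixed or inverted by $\iota$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:H}, the numbers $a+\zeta^jb$ and $a+\zeta^{-j}b$ agree modulo $p$-th powers. By the Kummer description, the fixed field of $G^2$ therefore lies in the field obtained from $F$ by adjoining the $p$-th roots of
\[
1-\zeta^j\quad(1\le j\le2m)\qquad\text{and}\qquad a+\zeta^jb\quad(1\le j\le m).
\]
Thus $g_1\le3m$, and $G^1/G^2$ is a quotient of $\Hom(\mathcal U,\mu_p)$. It follows that $g_1\le\rho$ and that $\iota$ acts by $-1$ on $G^1/G^2$.

Let $G$ act on $J/J^{n+1}$ through its action on $\Pi$, and on $\Lambda/J^n$ by $\lambda\mapsto\kappa(\sigma)\sigma(\lambda)$. For $k\le n$, an element $\sigma\in G^1$ lies in $G^k$ exactly when $\sigma-1$ raises both $J$-adic filtrations by $k$. So $\cG=G^1/G^n$ is a unipotent matrix group. For $p>2n$, the Lazard correspondence shows that $\fg=\log\cG$ is a Lie algebra over $\F_p$ with $\fg/[\fg,\fg]\simeq\cG^{\rm ab}$.

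Choose a complement to $\cG$ in $G/G^n$ that contains $\iota$. Its subgroup $\Gal(F/K)$ acts on the graded pieces of each module by distinct characters $\omega^k$, so it splits both filtrations. This gives an $\iota$-stable grading $\fg=\fg_1\oplus\dots\oplus\fg_{n-1}$, where $\fg_k$ is the $\omega^k$-eigenspace and $\log(G^k/G^n)=\bigoplus_{j\ge k}\fg_j$. In particular $\dim\fg_k=g_k$.

By Lemma~\ref{lem:unram}, $\cG^{\rm ab}$ is a quotient of $\cX$. By Lemma~\ref{lem:cyclo}(2) and the bound for $g_1$, the algebra $\fg$ is generated by at most $\rho$ eigenvectors of $\iota$ in each degree. Their exponentials give (3), and \eqref{eq:lie} gives (1). Finally, $\iota$ acts trivially on $[\fg_1,\fg_1]$, which gives (2).
\end{proof}

For the action on $\Pi$ alone we have a bound that holds in every depth.

\begin{lemma}\label{lem:char0}
For every $k\ge1$, each subgroup of the image of $G^1$ in $\Aut(\Pi/\Pi_{k+2})$ is generated by at most $2(\rho+1)^k$ elements.
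\end{lemma}

\begin{proof}
Let $C_j\subset\Pi_j$ be the terms of the lower central series of $\Pi$. Let $\mathcal H$ be the image of $\Gal_{K(\mu_{p^\infty})}$ in $\Aut(\Pi/C_{k+2})$. It has a central filtration whose $j$-th quotient, for $1\le j\le k$, embeds in $\Hom(C_1/C_2,C_{j+1}/C_{j+2})$. As a $\Gal_K$-module, this last group is a sum of copies of $\Z_p(j)$.

The $\Q_p$-Lie algebra of $\mathcal H$ is therefore graded by the eigenspaces of an element of $\Gal_K$ whose cyclotomic character has infinite order. Its abelianization has the form $\bigoplus_j\Q_p(j)^{e_j}$. By \eqref{eq:loops}, $e_1\le\operatorname{rank}\mathcal U=\rho$. For $j\ge2$, Lemma~\ref{lem:unram}, inflation--restriction and Lemma~\ref{lem:cyclo}(1) give $e_j\le\rho$. So $\dim\mathcal H\le\sum_{j=1}^k(\rho+1)^j$ by \eqref{eq:lie}.

Since $\Gal(K(\mu_{p^\infty})/F)$ is procyclic, the image of $G^1$ in $\Aut(\Pi/C_{k+2})$ has a subnormal series with at most $1+\dim\mathcal H\le2(\rho+1)^k$ procyclic factors. This property passes to quotients and closed subgroups.
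\end{proof}

\section{Construction of the covers}\label{sec:covers}

\begin{defi}
A \emph{cover of type $(i,j,w)$} is a $p$-cover over a number field $L$ with $[L:\Q]\le rp^j$, such that:
\begin{itemize}
\item all the points above $1$, and at least one point above $\xi$, are $L$-rational;
\item it has an elementary abelian $p$-group $A$ of deck transformations of rank at least $w$, and its degree is at most $p^i|A|$.
\end{itemize}
\end{defi}

We look for covers in which $w$ is large compared with $i$ and $j$.

\begin{lemma}\label{lem:subgroups}
Let $H'\lhd H$ be open subgroups of $\Pi$, with $[\Pi:H]=p^i$ and $H/H'$ elementary abelian of rank at least $w$. Suppose that $H'$ contains $\kappa(\sigma)$ and $\gamma^{-1}\sigma(\gamma)$ for all $\sigma\in G^n$ and $\gamma\in\Pi$. Then there is a cover of type $(i,\,1+g_1+\dots+g_{n-1},\,w)$.
\end{lemma}

\begin{proof}
The subgroup $H'$ is $G^n$-stable, so $\Pi\rtimes G^n$ acts on $\Pi/H'$. This defines a $p$-cover over the fixed field of $G^n$, on which $H/H'$ acts by deck transformations. The section at $1$ fixes every coset, and the section at $\xi$ fixes the coset $H'$.
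\end{proof}

\subsection{Covers of bounded depth}

\begin{prop}\label{prop:small}
There is a cover of type $(0,1,\rho)$ and degree $p^\rho$. If $p$ is large in terms of $r$, then for each $2\le m\le\rho$ there is a cover of type $(2m-1,\,3m+1,\,m^2-m-\rho)$.
\end{prop}

\begin{proof}
For the first cover, adjoin to $F(u)$ the $p$-th roots of the functions $\varphi_{\zeta^j,\zeta^{-j}}$, $1\le j\le\rho$. These functions have simple zeros and poles, and their divisors are disjoint, so the geometric Galois group is $(\Z/p)^\rho$. They take the value $1$ at $u=1$. By \eqref{eq:H}, their values at $\xi$ are $p$-th powers in $K$.

For the second, we use the set $E_m$ and take $n=2$, $H=\Pi_2$ and $H'=\kappa(G^2)\Pi_3$. By \eqref{eq:equiv}, $\kappa$ induces an $\iota$-equivariant homomorphism $G^2/G^3\to\gr_2\Pi=\bigwedge^2V$. The minus part of the target is $V^+\otimes V^-$, of dimension $m(m-1)$. By Proposition~\ref{prop:growth}, the cokernel has dimension at least $m(m-1)-\rho$, and $g_1\le3m$.
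\end{proof}

In the rest of this section $m=\rho$, so that $d=r-2$ and $\rho+1\le0.51\,d$. For $k<p$, Brandt's formula \cite[Chapter 8]{Reu} says that an element $\sigma\in\{1,\iota\}$ has character $\frac1k\sum_{e\mid k}\mu(e)\Tr(\sigma^e|V)^{k/e}$ on $\gr_k\Pi$. Since $\Tr(\iota|V)=1$, we obtain
\begin{equation}\label{eq:witt}
\dim\gr_k\Pi\le d^k/k,\qquad\dim(\gr_k\Pi)^\pm\ge0.49\,d^k/k\qquad(k<p).
\end{equation}
Put $i_n=\log_p[\Pi:\Pi_n]$. For $n\ge2$ and $p$ large in terms of $r$ and $n$, \eqref{eq:witt} and Proposition~\ref{prop:growth} give
\begin{equation}\label{eq:in}
1+g_1+\dots+g_{n-1}\le i_n\le 2d^{n-1}/(n-1).
\end{equation}

\begin{prop}\label{prop:medium}
Let $n\ge2$, and let $p$ be large in terms of $r$ and $n$. There is a cover of type $(i_n,i_n,w_n)$, where $w_n=d^{n+1}/(3(n+1))$.
\end{prop}

\begin{proof}
Take $H=\Pi_n$. Let $H'$ be generated by $\Pi_{n+2}$ and the elements listed in Lemma~\ref{lem:subgroups}. The group $\Pi_n/\Pi_{n+2}$ is elementary abelian and $G^n$ acts trivially on it. So $\kappa$ induces a homomorphism $G^n/G^{n+2}\to\Pi_n/\Pi_{n+2}$. The rule $(\sigma,\gamma)\mapsto\gamma^{-1}\sigma(\gamma)$ induces a bilinear map $G^n/G^{n+1}\times V\to\gr_{n+1}\Pi$. Hence the rank of $H/H'$ is at least
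\[
\dim\gr_{n+1}\Pi-g_{n+1}-(d+1)g_n\ge\frac{d^{n+1}}{n+1}\Big(0.98-0.51^3-1.01\cdot\tfrac32\cdot0.51^2\Big)\ge w_n .
\]
We conclude by Lemma~\ref{lem:subgroups} and \eqref{eq:in}.
\end{proof}

\subsection{Covers of arbitrary size}
For a given $p$, Proposition~\ref{prop:medium} supplies only finitely many covers, because Lemma~\ref{lem:cyclo}(2) is not uniform in $k$. Beyond a fixed depth we shall use only the uniform parts (1) and (3) of that lemma.

\begin{prop}\label{prop:large}
There is an integer $n_0=n_0(r)\ge3$ such that, if $p$ is large in terms of $r$, there is a cover of type $(i,i,20i)$ for every integer $i\ge i_{n_0}$.
\end{prop}

\begin{proof}
We take $n_0$ large in terms of $r$, and then $p>n_0$ large enough for Proposition~\ref{prop:growth} to hold with $n=n_0$. In this proof, $o(1)$ tends to $0$ as $n_0\to\infty$, uniformly in everything except $r$.

Put $t=3/(2d)$. Then $(\rho+1)t<0.8$ and $\rho t/(1-t)<0.8$. For a finite-dimensional space $X$ with a finite decreasing filtration $X=X_0\supset X_1\supset\cdots$, define its weight by
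\[
\|X\|=\sum_k t^k\dim\gr_kX=(1-t)\sum_kt^k\dim(X/X_{k+1}).
\]
Subspaces and quotients carry the induced filtrations, so the weight is additive. By the second formula, if a surjection $X\to X'$ raises the filtration by at least $k$, then $\|X'\|\le t^k\|X\|$.

\smallskip\noindent
\emph{Step 1: the subgroups.}
Let $\cN\subset\Pi_{n_0+1}$ be the closed normal subgroup generated by $\cN_0$ and the elements $\gamma^{-1}\sigma(\gamma)$, for $\sigma\in G^{n_0}$ and $\gamma\in\Pi$. It is $G$-stable.

By Lemma~\ref{lem:char0}, the image of $G^{n_0}$ in $\Aut(\Pi)$ has a set of topological generators made of at most $2(\rho+1)^k$ automorphisms that are trivial modulo $\Pi_{k+1}$, for each $k\ge n_0$. To generate $\cN$ it is enough to let $\sigma$ run over this set and $\gamma$ over a basis of $\Pi$. So $\cN$ has normal generators $\eta\in\Pi_{k(\eta)}$ with
\begin{equation}\label{eq:rel}
\sum_\eta t^{k(\eta)}\le rt^p+\sum_{k\ge n_0}2d(\rho+1)^kt^{k+1}=o(1).
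\end{equation}

\emph{From now on $G$ acts through the twisted action $*$.} The map $\kappa:G^{n_0}\to\Pi/\cN$ is a homomorphism, and it is $G$-equivariant by \eqref{eq:equiv}. Let $R\subset\Pi_{n_0}$ be the preimage of its image. This is a closed $G$-stable subgroup. Call a subgroup $H$ \emph{admissible} if it is $G$-stable and
\[
R\,\Pi_{n+1}\subset H\subset R\,\Pi_n\qquad\text{for some }n\ge n_0 .
\]
Fix such $H$ and $n$, and write $[\Pi:H]=p^i$. We shall show that $H$ has an elementary abelian quotient of rank at least $20i$ in which $R$ dies.

\smallskip\noindent
\emph{Step 2: the abelianization of $H$.}
Let $J_H$ be the augmentation ideal of $\F_p[[H]]$. Put $B=\Lambda/J_H\Lambda$ and $W=H/H^p[H,H]$. The map $\gamma\mapsto\gamma-1$ identifies $W$ with $J_H\Lambda/J_HJ$, so we have an exact sequence of $G$-modules
\[
0\to W\to J/J_HJ\to B\to\F_p\to0 .
\]
With the filtrations induced by the powers of $J$, it remains exact on graded pieces. The ideal $J$ is a free left $\Lambda$-module on lifts of a basis of $V$, so $\gr_k(J/J_HJ)=\gr_{k-1}B\otimes V$. Writing $\|X\|_\iota=\|X^+\|-\|X^-\|$, we find
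\begin{equation}\label{eq:schreier}
\|W\|=(dt-1)\|B\|+1=\tfrac12\|B\|+1,\qquad\|W\|_\iota=(t-1)\|B\|_\iota+1 .
\end{equation}

The algebra $\gr\Lambda$ is the restricted enveloping algebra of $\gr\Pi$ \cite{Quillen}. The space $\gr B$ is a quotient of $\gr\Lambda/(\gr H)\gr\Lambda$. Both have dimension $p^i$, by the Poincar\'e--Birkhoff--Witt theorem, so they are equal. Choose homogeneous eigenvectors $y_1,\dots,y_i$ of $\iota$ that span a complement to $\gr H$ in $\gr\Pi$, with degrees $k_a$ and signs $\varepsilon_a$. The ordered monomials in the $y_a$ with exponents less than $p$ form a basis of $\gr B$. Hence
\[
\|B\|=\prod_{a=1}^i\sum_{e=0}^{p-1}t^{ek_a},\qquad\|B\|_\iota=\prod_{a=1}^i\sum_{e=0}^{p-1}(\varepsilon_at^{k_a})^e .
\]
All the $k_a$ are at most $n$, so
\begin{equation}\label{eq:logB}
\log\|B\|\ge it^n/2 .
\end{equation}
In the second product, the factors with $\varepsilon_a=-1$ lie in $(0,1]$. Since $H\subset\Pi_{n_0}$, the $y_a$ include a basis of $\gr_{n_0-1}\Pi$. By \eqref{eq:witt}, both $\log\|B\|$ and $\log(\|B\|/\|B\|_\iota)$ are therefore at least $(3/2)^{n_0-1}/(5n_0)$. In particular
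\begin{equation}\label{eq:Bbig}
d^{2n_0}=o(1)\|B\|,\qquad\|W^\pm\|=\big(\tfrac14+o(1)\big)\|B\|,
\end{equation}
where the second estimate uses \eqref{eq:schreier}.

\smallskip\noindent
\emph{Step 3: killing $\cN$ and the action of $G^1$.}
In $J/J_HJ$ we have $\gamma\eta\gamma^{-1}-1=\gamma(\eta-1)$, because $\gamma\eta\gamma^{-1}\in H$. So the image of $\cN$ in $W$ is $\sum_\eta B(\eta-1)$. By \eqref{eq:rel} it has weight $o(1)\|B\|$. The quotient $W_1$ of $W$ by this image thus satisfies $\|W_1^\pm\|=(\frac14+o(1))\|B\|$.

An element $\sigma\in G^{n_0}$ acts on $H/\cN$ as conjugation by $\kappa(\sigma)\in H$, so it acts trivially on $W_1$. Let $\sigma\in G^k/G^{n_0}$ be one of the generators of $\cG=G^1/G^{n_0}$ given by Proposition~\ref{prop:growth}(3). On $W_1$, the operator $\sigma-\sigma^{-1}$ has the same image as $\sigma-1$. It raises the filtration by $k$, and it commutes or anticommutes with $\iota$. So the plus part of its image has weight at most $t^k\max\{\|W_1^+\|,\|W_1^-\|\}$.

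Let $W_2$ be the plus part of the space of $G^1$-coinvariants of $W_1$. As $G/G^1$ is abelian, $W_2$ is a quotient of $W_1$ as a $G$-module. Since $\sum_{k\ge1}\rho t^k<0.8$, we have
\begin{equation}\label{eq:W2}
\|W_2\|\ge\big(\tfrac1{20}-o(1)\big)\|B\| .
\end{equation}

\smallskip\noindent
\emph{Step 4: killing $R$.}
Let $\bar R$ be the image of $R$ in $W_2$. The surjection $\kappa:G^{n_0}\to\bar R$ is $G$-equivariant. Dividing $G^1$ by its kernel, we obtain a central extension
\[
1\to\bar R\to\mathcal E\to\cG\to1,
\]
which is unramified outside $rp$ by Lemma~\ref{lem:unram}. It gives an equivariant exact sequence
\[
H_2(\cG,\F_p)\to\bar R\to H_1(\mathcal E,\F_p),
\]
whose last term is a quotient of $\cX$. A group of order $p^j$ has a presentation with at most $j^2$ relations, so $\dim H_2(\cG,\F_p)\le d^{2n_0}$ by \eqref{eq:in}.

The group $\Gal_K$ acts on $\gr_k\bar R$ by $\omega^k$, the element $\iota$ acts trivially, and $\gr_k\bar R=0$ for $k<n_0$. Since $G/G^1$ has order prime to $p$, Lemma~\ref{lem:cyclo}(3) gives
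\[
\|\bar R\|\le\sum_{k\ge n_0}\big(\dim\cX_k^++d^{2n_0}\big)t^k\ll d^{2n_0}.
\]
Put $A=W_2/\bar R$. By \eqref{eq:Bbig} and \eqref{eq:W2}, $\|A\|\ge\|B\|/25$ for large $n_0$. As $H=R\,(H\cap\Pi_n)$, we have $\gr_kA=0$ for $k<n$. Using \eqref{eq:logB}, we conclude that for large $n_0$
\[
\dim A\ge t^{-n}\|A\|\ge\frac{\|B\|}{50\log\|B\|}\;i\ge20\,i .
\]
The kernel $H'$ of $H\to A$ contains $R$. By Lemma~\ref{lem:subgroups}, applied to $G^{n_0}$, and by \eqref{eq:in}, we obtain a cover of type $(i,i,20i)$.

\smallskip\noindent
\emph{Step 5: all indices occur.}
The group $G$ acts on $\gr_n\Pi$ through $\{\pm1\}\times\F_p^\times$, so it preserves a full flag. Multiplying the preimages of these subspaces by $R$, for all $n\ge n_0$, we get a descending chain of admissible subgroups. It starts at $\Pi_{n_0}$, each step has index $1$ or $p$, and its intersection is $R$. If it became stationary, $R$ would be admissible. This contradicts Step 4, since $A=0$ when $H=R$. Hence every $i\ge i_{n_0}$ occurs.
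\end{proof}

\section{The equation $x^r+y^r=Cz^p$}

\subsection{Excluding intervals of heights}

\begin{lemma}\label{lem:interval}
Let $p$ be large in terms of $r$ and let $\xi$ satisfy \eqref{eq:H}. If there is a cover of type $(i,j,w)$ with $j\ge1$, then the inequalities
\[
p^{12i+5j}\le h(\xi)\le p^{\,w-j-1}
\]
cannot both hold.
\end{lemma}

\begin{proof}
Suppose that they do, and write $h=h(\xi)\ge p^5$. The numerator of $\xi-1$ is at most $2e^h$ in absolute value, so $s\le2h$. Since also $p^i\le h$, we may take $M=\lceil2rp^jh\rceil$ in Theorem~\ref{thm:runge}. For large $p$ we have $|A|\ge p^{j+1}h\ge c_0M$.

The elements of $A$ are defined over $L$. After dividing the cover by a subgroup of $A$, we may thus assume that $c_0M\le|A|<pc_0M$. Then $\log N\ll\log h$, and Theorem~\ref{thm:runge} gives
\[
h\ll p^{11i+4j}(\log h)^5\le h^{11/12}(\log h)^5 .
\]
This is impossible for large $p$.
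\end{proof}

\begin{thmA}
Let $r>10^4$ be a prime. For all primes $p$ that are large enough in terms of $r$, the following holds. If $a,b$ are coprime integers with $a+b\neq0$, and $(a^r+b^r)/(a+b)$ is a power of $r$ times a $p$-th power, then $\log\max\{|a|,|b|\}<p^5$.
\end{thmA}

\begin{proof}
We may assume that $\max\{|a|,|b|\}>1$, so that $b\neq0$. The ideals $(a+\zeta^jb)$, $1\le j<r$, are pairwise coprime away from $1-\zeta$. Hence $(a+\zeta b)=(1-\zeta)^e\mathfrak a^p$ for some ideal $\mathfrak a$. If $p$ does not divide the class number of $K$, then $\mathfrak a$ is principal. So $\xi=-a/b$ satisfies \eqref{eq:H}, and $h(\xi)=\log\max\{|a|,|b|\}$.

Let $n_0$ be as in Proposition~\ref{prop:large}. For large $p$, Lemma~\ref{lem:interval} shows that $\log_ph(\xi)$ lies in none of the intervals in the following table.
\[
\begin{array}{|c|c|c|}
\hline
\text{Proposition}&\text{Interval}&\text{Range}\\
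\hline\hline
\ref{prop:small}&[5,\ \rho-2]&\\
\hline
\ref{prop:small}&[39m-7,\ m^2-4m-\rho-2]&\lfloor\rho/39\rfloor\le m\le\rho\\
\hline
\ref{prop:medium}&[17i_n,\ w_n-i_n-1]&2\le n<n_0\\
\hline
\ref{prop:large}&[17i,\ 19i-1]&i\ge i_{n_0}\\
\hline
\end{array}
\]
We check that each interval reaches the next one.
\begin{itemize}
\item The first does because $39\lfloor\rho/39\rfloor-7\le\rho-2$.
\item In the second row $m\ge128$ and $\rho\le39(m+1)$, so $m^2-4m-\rho-2\ge39(m+1)-7$. For $m=\rho$ the right endpoint is $\rho^2-5\rho-2\ge17d=17i_2$.
\item In the third row, \eqref{eq:in} gives $17i_{n+1}+i_n+1\le38d^n/n\le w_n$.
\item In the last row $i\ge9$, so $19i-1\ge17(i+1)$.
\end{itemize}
The intervals therefore cover $[5,\infty)$, and $h(\xi)<p^5$.
\end{proof}

\subsection{Solutions of small height}

\begin{thmB}
Let $r>10^4$ be a prime and let $C$ be a non-zero integer with no prime factor congruent to $1$ modulo $r$. For all primes $p$ that are large enough in terms of $r$ and $C$, every primitive solution $(a,b,c)$ to $x^r+y^r=Cz^p$ satisfies $|c|\le1$.
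\end{thmB}

\begin{proof}
Here the implied constants may depend on $C$. Suppose that $|c|\ge2$. Then $b\ne0$ and $a+b\ne0$. Put $\xi=-a/b$ and $h=h(\xi)$. From $2e^{rh}\ge2^p$ we get $h\gg p$.

The integers $a+b$ and $(a^r+b^r)/(a+b)$ are coprime away from $r$. The second one is positive, and its prime factors other than $r$ are $1$ modulo $r$, so they do not divide $C$. It is therefore a power of $r$ times a $p$-th power. By Theorem A and its proof, $h<p^5$ and $\xi$ satisfies \eqref{eq:H}.

Every prime factor of $a+b$ that does not divide $rC$ occurs with exponent at least $p$. So the number $s$ of Theorem~\ref{thm:runge} satisfies $s\ll1+h/p$. We apply that theorem to the first cover of Proposition~\ref{prop:small}, for which $I=1$ and $N=|A|=p^\rho$. We take
\[
M=rps\ll p+h\ll h .
\]
As $h<p^5$, the condition $|A|\ge c_0M$ holds for large $p$. We obtain $h^5\ll h^4(\log p)^5$. Hence $p\ll h\ll(\log p)^5$, which is false for large $p$.
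\end{proof}

\begin{thmC}
Let $r>10^4$ be a prime. For all sufficiently large primes $p$ the equation $x^r+y^r=z^p$ has no non-trivial primitive solutions. Moreover, there are only finitely many coprime pairs $(a,b)$ for which $a^r+b^r$ is a perfect power.
\end{thmC}

\begin{proof}
By Theorem B with $C=1$, a primitive solution with $p$ large has $|c|\le1$. If $|c|=1$, then $a^r+b^r=\pm1$, which forces $ab=0$. This proves the first claim.

A perfect power is a $p$-th power for some prime $p$. For each of the finitely many primes $p$ not covered by the first claim we have $2/r+1/p<1$, so there are finitely many primitive solutions by \cite[Theorem 2]{DG}.
\end{proof}

\end{document}
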